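\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Thmint}{Theorem}
\renewcommand{\theThmint}{\Alph{Thmint}}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}
\newcommand{\Cs}{C$^\ast$}
\newcommand{\rc}{\rtimes_{\mathrm r}}
\newcommand{\IK}{\mathbb K}
\newcommand{\IB}{\mathbb B}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\fH}{\mathfrak H}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\Ad}{Ad}
\title[Weak containment without amenability]{Non-amenable actions whose full and reduced crossed products coincide}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We show that every second countable locally compact non-exact group has a non-amenable action on a simple separable nuclear \Cs-algebra whose full and reduced crossed products coincide. Hence this coincidence does not characterize amenability for actions of discrete groups. We also construct a non-amenable minimal Cantor system with coinciding crossed products, and a finitely generated group whose two crossed products differ for every action on a unital \Cs-algebra.
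\end{abstract}
\maketitle

\section{Introduction}
An action of a locally compact group $G$ on a \Cs-algebra $A$ has the \emph{weak containment property} (WCP) if the quotient map $A\rtimes G\to A\rc G$ is injective. Amenable actions have the WCP. Answering two questions of Anantharaman-Delaroche \cite{Ana}, Suzuki \cite{Suz} proved that every second countable locally compact non-amenable group has simple $G$-\Cs-algebras $A$, $B$ and a non-degenerate $G$-embedding $A\to M(B)$ such that $A$ has the WCP and $B$ does not. Ozawa and Suzuki \cite{OS} later gave a general construction of amenable actions on simple \Cs-algebras, and showed that only exact groups act amenably on unital ones. These results leave the following questions open.
\begin{enumerate}[\upshape(1)]
\item {\it Does the WCP imply amenability of the action when $G$ is discrete?} (See \cite{BEW2}.)
\item {\it Must a discrete group be exact if it acts on a compact space with the WCP?} (See \cite{Ana16}, \cite{BEW1}.)
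\item {\it Can the algebras in Suzuki's theorem be chosen unital for every $G$?} (See \cite{Suz}.)
\end{enumerate}
We answer all three in the negative. The first theorem strengthens Suzuki's theorem for every non-exact group.

\begin{Thmint}\label{Thm:A}
Let $G$ be a second countable locally compact non-exact group. Then there is a non-degenerate inclusion $A\subset B$ of simple separable nuclear $G$-\Cs-algebras, with a $G$-conditional expectation, such that
\[A\rtimes G=A\rc G,\qquad B\rtimes G\neq B\rc G,\]
and $A\rtimes G$ is not nuclear. In particular the action on $A$ is not amenable.
\end{Thmint}

To our knowledge these are the first non-amenable actions of discrete groups with the WCP. For a suitable group the algebra can be taken commutative and unital.

\begin{Thmint}\label{Thm:B}
There are a finitely generated non-exact group $G$ and a minimal action of $G$ on the Cantor set $X$ such that
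\[C(X)\rtimes G=C(X)\rc G.\]
This action is not amenable. Moreover, there is a unital inclusion $A\subset B$ of Kirchberg $G$-algebras, with a $G$-conditional expectation, such that $A\rtimes G=A\rc G$ and $B\rtimes G\neq B\rc G$.
\end{Thmint}

The unital form of Suzuki's theorem also holds for all second countable locally compact non-amenable exact groups (Remark \ref{Rem:exact}). It does not hold in general.

\begin{Thmint}\label{Thm:C}
There is a finitely generated group $G$ such that $A\rtimes G\neq A\rc G$ for every nonzero unital $G$-\Cs-algebra $A$.
\end{Thmint}

The proof also shows that the injective group \Cs-algebra $\mathrm C^*_{\rm inj}(G)$ of this group differs from $\mathrm C^*_{\rm r}(G)$, which answers a question in Section 7 of \cite{BEW1}. We do not know whether question (1) has a positive answer for exact discrete groups acting on noncommutative algebras. Nor do we characterize the groups having a unital action with the WCP.

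We finish the introduction with the closest earlier work. For exact groups acting on commutative algebras, the WCP is equivalent to amenability, by Matsumura \cite{Mat} and Buss--Echterhoff--Willett \cite{BEW2}. Theorem \ref{Thm:B} shows that exactness cannot be dropped there. The paper \cite{BEW2} contains a non-amenable action of the connected group $\mathrm{PSL}(2,\mathbb C)$ with the WCP. Fu--Li--Zhang \cite{FLZ} (see also Deng--Tian \cite{DT}) recently proved that, for discrete $G$, the algebra $\ell^\infty(G)$ has the WCP only if $G$ is exact.

Willett \cite{Wil} and Alekseev--Finn-Sell \cite{AFS} found non-amenable groupoids with the WCP, and we borrow their idea of approximating full norms by finite quotients of free groups. The use of Kirchberg's theorem in Lemma \ref{Lem:corner} follows \cite{BEW1}. Extracting subgraphs of large girth from expansion goes back to Kun \cite{Kun}. Such subgraphs are also used in \cite{FLZ}, as are signed distance kernels like the one in our proof of Theorem \ref{Thm:C}. Our groups rely on Osajda's labellings \cite{Osa}, and covers of labelled graphs were used as relators in \cite{AO} and \cite{Osa}.

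\subsection*{Notation}
\begin{itemize}
\item The symbols $\rtimes$, $\rc$ and $\otimes$ denote the full crossed product, the reduced crossed product and the minimal tensor product. The canonical unitaries are $u_g$.
\item If a discrete group acts on a set from the right, it acts on functions by $(g\cdot a)(y)=a(yg)$. A left action is turned into a right action by $y\cdot g=g^{-1}y$.
\item $F$ is the free group on a finite set $S$, and $S^\pm=S\cup S^{-1}$.
\item A \emph{labelled graph} has oriented edges labelled by $S$, with at most one incoming and one outgoing edge of each label at each vertex. A path is \emph{reduced} if it does not backtrack. We identify a graph with its vertex set when no confusion can arise.
\item $\Prob(T)\subset\ell^1(T)$ is the set of probability measures on a countable set $T$.
\end{itemize}

\section{Simple ambient algebras and covers of graphs}
We use the following standard facts.
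\begin{enumerate}[\upshape(W1)]
\item If $D\subset A$ is a $G$-ideal or the range of a $G$-conditional expectation, then $D\rtimes G\subset A\rtimes G$. Hence the WCP passes from $A$ to $D$. In the second case $D\rtimes G$ is the range of a conditional expectation.
\item The WCP passes to extensions and to closures of increasing unions. It is unaffected by tensoring with $(\IK(\fH),\Ad u)$, where $u$ is a unitary representation.
\item If $G$ acts properly on $W$, then $A\otimes C_0(W)$ has the WCP for every $A$. Hence a covariant representation of $A$ factors through $A\rc G$ if it commutes with a non-degenerate covariant representation of $C_0(W)$.
\end{enumerate}

The next construction is due to Kumjian \cite{Kum} and Meyer \cite{Mey}. Ozawa and Suzuki \cite{OS} showed that it preserves amenability. We need the corresponding statement for the WCP.

\begin{Lem}\label{Lem:simple}
Let $G$ be a second countable locally compact group and $D$ a nonzero separable nuclear $G$-\Cs-algebra. Then $D$ is contained non-degenerately in a simple separable nuclear $G$-\Cs-algebra $\cT(D)$, with a $G$-conditional expectation onto $D$, such that $\cT(D)$ has the WCP if and only if $D$ does. If $D$ is unital, then $\cT(D)$ is unital and purely infinite.
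\end{Lem}
\begin{proof}
Take a covariant representation $(\pi_0,u_0)$ on a separable space $\fH_0$ with $\pi_0$ faithful and non-degenerate. Let $(\pi,u)$ be its amplification to $\fH=\ell^2(\mathbb N)\otimes\fH_0$. Give the Hilbert $D$-module $E=\fH\otimes D$ the left action $\pi\otimes1$ and the diagonal $G$-action. Let $\cT(D)$ be the Toeplitz--Pimsner algebra, generated by $D$ and the creation operators $T_\xi$ on $\bigoplus_{n\ge0}E^{\otimes n}$. It is nuclear (\cite{BO}, Theorem 4.6.25). Compression to $E^{\otimes0}=D$ is a $G$-conditional expectation $\Phi$.

Let $x\in\cT(D)$ be positive and nonzero. Choose $\xi$ in the algebraic Fock module with $\langle\xi,x\xi\rangle\ne0$ and put $y=T_\xi^*xT_\xi$, so that $\Phi(y)\neq0$. Choose $h\in\fH_0$ with $\langle h,\pi_0(\Phi(y))h\rangle=1$. For $a\in D$ put $\xi_j=\delta_j\otimes h\otimes a$. Then $T_{\xi_j}^*T_\eta\to0$ for all $\eta\in E$, so $T_{\xi_j}^*yT_{\xi_j}\to a^*a$. This proves simplicity. In the unital case, $a=1$ gives pure infiniteness.

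One implication concerning the WCP is (W1). Assume that $D$ has the WCP. Let $\mathcal K_n$ be the closed span of the $T_\xi T_\eta^*$ with $\xi,\eta\in E^{\otimes n}$. Equivariantly, $\mathcal K_n\cong\IK(\fH^{\otimes n})\otimes D$. The algebra $\mathcal K_0+\dots+\mathcal K_n$ is an extension of $\mathcal K_0+\dots+\mathcal K_{n-1}$ by $\mathcal K_n$. By (W2), the fixed point algebra $\mathcal F$ of the gauge action has the WCP. The kernel of $\cT(D)\rtimes G\to\cT(D)\rc G$ is gauge invariant. Its gauge fixed elements lie in the image of $\mathcal F\rtimes G=\mathcal F\rc G$, which maps injectively to $\cT(D)\rc G$. Averaging over the circle shows that the kernel is zero.
\end{proof}

\begin{Prop}\label{Prop:pair}
In Lemma \ref{Lem:simple}, assume that $G$ is not amenable. Then $A=\cT(D)$ is contained non-degenerately in a simple separable nuclear $G$-\Cs-algebra $B$ without the WCP, with a $G$-conditional expectation onto $A$. If $D$ is unital, then $B$ is unital and purely infinite.
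\end{Prop}
\begin{proof}
We adapt an idea from \cite{Suz}. Represent $A$ faithfully, non-degenerately and covariantly on a separable space $\fH$, with infinite multiplicity. The quotient map $A+\IK(\fH)\to A$ is a $G$-conditional expectation. The ideal $\IK(\fH)$ fails the WCP, by (W2) and Hulanicki's theorem. So $B=\cT(A+\IK(\fH))$ fails it as well.
\end{proof}

\begin{Lem}\label{Lem:sep}
Let $G$ be a countable discrete group and $M$ a $G$-\Cs-algebra. Every separable subset of $M$ lies in a separable $G$-\Cs-subalgebra $M_0$ with $M_0\rtimes G\subset M\rtimes G$. If $M$ is generated by projections, then $M_0$ can be chosen so too.
\end{Lem}
\begin{proof}
The algebra $M\rtimes G$ is the inductive limit of the full crossed products of the separable $G$-\Cs-subalgebras (generated by projections, in the second case). So we can choose such subalgebras $M_1\subset M_2\subset\cdots$, containing the given set, such that each element of $M_i\rtimes G$ has the same norm in $M_{i+1}\rtimes G$ as in $M\rtimes G$. Let $M_0$ be the closure of their union.
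\end{proof}

Let $\Theta$ be a labelled graph. For a reduced word $w$, define $v_w\in\IB(\ell^2(\Theta))$ by $(v_w\xi)(y)=\xi(yw)$ if $w$ can be read along a path from $y$, and $(v_w\xi)(y)=0$ otherwise. A finite formal sum $b=\sum a_wv_w$ with $a_w\in\ell^\infty(\Theta)$ acts on $\ell^2(\Lambda)$ for every cover $\Lambda\to\Theta$, by pulling back labels and functions. Denote the norm of this operator by $\|b\|_\Lambda$. Denote by $\|b\|_{\max}$ the norm of $\sum a_wv_w\otimes u_w$ in $\IB(\ell^2(\Theta))\otimes \mathrm C^*(F)$.

\begin{Lem}\label{Lem:cover}
Let $\Theta$ be a finite connected labelled graph and $n\ge1$. There are finite connected normal covers $\Lambda\to\Theta$ of arbitrarily large girth such that
\[\|b\|_{\max}\le(1+1/n)\|b\|_\Lambda\quad\text{for all } b=\sum\nolimits_{|w|\le n}a_wv_w.\]
\end{Lem}
We call such a cover \emph{$n$-fine}.
\begin{proof}
By Theorem 2.2 of \cite{LS}, the representations factoring through finite quotients of $F$ separate the points of $\mathrm C^*(F)$. For a finite quotient $Q$, consider the cover $\Theta\times Q$ given by $(y,q)s=(ys,qs)$. Along the directed set of finite quotients, $\|b\|_{\Theta\times Q}$ increases to $\|b\|_{\max}$. The sums in question form a finite dimensional space, so the inequality holds for $\Theta\times Q$ once $Q$ is large. Since $F$ is residually finite, the girth tends to infinity. The group $Q$ acts on $\Theta\times Q$ by deck transformations, transitively on the fibres. Hence the components are isomorphic normal covers, and we take one of them.
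\end{proof}

\begin{Lem}\label{Lem:corner}
Let $W$ be a right $F$-set. Suppose that the subgraph of the Schreier graph induced on $Y\subset W$ has finite components $\Theta_1,\Theta_2,\dots$, and let $\Lambda_n\to\Theta_n$ be $n$-fine. Let $p$ and $p_m$ be the characteristic functions of $Y$ and $\bigsqcup_{n\ge m}\Theta_n$. For a reduced word $w=s_1\cdots s_j$, identify $v_w$ with $pu_{s_1}p\cdots pu_{s_j}p\in\ell^\infty(W)\rtimes F$. Then every finite sum $b=\sum a_wv_w$ with $a_w\in\ell^\infty(Y)$ satisfies
\[\lim_{m}\|bp_m\|_{\ell^\infty(W)\rtimes F}\le\limsup_{n}\|b\|_{\Lambda_n}.\]
\end{Lem}
\begin{proof}
The diagonal expectation onto $\ell^\infty(W)$ is equivariant. By (W1) and Kirchberg's theorem (\cite{BO}, Theorem 13.2.1),
\[\ell^\infty(W)\rtimes F\subset\IB(\ell^2(W))\rtimes F\cong\IB(\ell^2(W))\otimes_{\max}\mathrm C^*(F)=\IB(\ell^2(W))\otimes \mathrm C^*(F).\]
Under this embedding $b$ becomes $\sum a_wv_w\otimes u_w$. Hence $\|bp_m\|=\sup_{n\ge m}\|b|_{\Theta_n}\|_{\max}$, and the claim follows from fineness.
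\end{proof}

The last lemma of this section is a variant of results in \cite{Kun} and \cite{FLZ}.

\begin{Lem}\label{Lem:girth}
Let $G$ be a second countable locally compact non-exact group. There are a set $Z\subset G$ and finite connected graphs $\Theta_n$ with vertices in $Z$ such that:
\begin{enumerate}[\upshape(1)]
\item $\sup_{g\in G}|Z\cap gK|<\infty$ for every compact set $K$;
\item the elements $x^{-1}y$, for $x,y$ adjacent in some $\Theta_n$, lie in one compact set;
\item all degrees are at least $3$, and the girth of $\Theta_n$ tends to infinity.
\end{enumerate}
\end{Lem}
\begin{proof}
Fix a proper left invariant compatible metric on $G$, and let $Z$ be a maximal $1$-separated set. Then (1) holds. If $Z$ had property A, then $G$ would be amenable at infinity, hence exact (\cite{DL}, \cite{BCL}, \cite{Ana}). So $Z$ fails property A. By Elek's theorem \cite{Ele} (in the form of Proposition 2.2 of \cite{FLZ}), there are $r,\ve>0$ with the following property. For each $N$ there is a finite nonempty $\Omega\subset Z$ such that every $E\subset\Omega$ of diameter at most $N$ has at least $\ve|E|$ points of $\Omega\setminus E$ within distance $r$.

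Join distinct points of $\Omega$ at distance at most $r$. Let $d\ge\ve$ bound the degrees, independently of $\Omega$. Put $M=1-\Delta/(2d)$, where $\Delta$ is the graph Laplacian. This is a symmetric stochastic matrix and a positive operator. By the Cheeger inequality, its compression to any set of diameter at most $N$ has norm at most $c:=1-\ve^2/(4d^2)$. Fix $j$ with $c^j\le1/100$. Given $n$, take $N\ge2njr$. Then all entries of $M^{jL}$ are at most $100^{-L}$ for $1\le L\le n$.

Form a random graph on $\Omega$ by joining distinct $x,y$ independently with probability $10M^j(x,y)$. The expected number of edges is at least $4.95|\Omega|$. For $3\le L\le n$, the expected number of cycles of length $L$ is at most $10^L\sum_xM^{jL}(x,x)\le10^{-L}|\Omega|$. So for some outcome, deleting an edge from each such cycle leaves at least $4|\Omega|$ edges. Now delete vertices of degree at most $2$, one at a time, as long as possible. This removes at most $2|\Omega|$ edges. Let $\Theta_n$ be a component of what remains. Its girth exceeds $n$, and its edges join points at distance at most $jr$.
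\end{proof}

\section{Geometry of some small cancellation groups}\label{Sec:sc}
In this section $\Theta_n$ denotes a sequence of non-bipartite $18$-regular Ramanujan graphs from \cite{LPS}. Their adjacency operators are at least $-2\sqrt{17}$, their girths tend to infinity, and their diameters are bounded by a constant times their girths. Put $\ell_n=\operatorname{girth}(\Theta_n)/20$. After passing to a subsequence we have $\ell_n>1$, and Theorem 2.7 of \cite{Osa} gives a labelling by a finite set $S$ with the following property: no reduced path of length at least $\ell_n$ in $\Theta_n$ has the same label as another path in $\bigsqcup_m\Theta_m$. We may assume that every letter is used.

Let $\Lambda_n\to\Theta_n$ be finite connected normal covers, with deck groups $Q_n$ and girths $\gamma_n\ge20\ell_n$. Put
\[G=\langle S\mid\text{labels of closed paths in }\Lambda_1,\Lambda_2,\dots\rangle.\]
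A reduced path of length at least $\ell_n$ in $\Lambda_n$ is determined by its label up to $Q_n$. So $\bigsqcup\Lambda_n$ satisfies the condition $Gr'(1/20)$. By Lemma 2.15 of \cite{GS}, every label preserving map from $\Lambda_n$ to the Cayley graph of $G$ is an isometric embedding with convex image. We call the images \emph{blocks of index $n$}, and write $\cP$ for the $G$-set of all blocks. For a block $P$ of index $n$ we write $\ell_P=\ell_n$, and likewise for other sequences. The property of the labelling gives the following.
\begin{enumerate}[\upshape(B1)]
\item A reduced path contained in two distinct blocks $P,P'$ has length less than $\min(\ell_P,\ell_{P'})$.
\item The stabilizer of a block of index $n$ is isomorphic to $Q_n$. In the Schreier graph of the right $F$-set $\cP$, the blocks containing $e$ induce the graph $\bigsqcup\Theta_n$.
\end{enumerate}
By convexity, the Cayley graph has no loops or multiple edges, and a geodesic $\alpha$ meets a block $P$ in a subpath or not at all. We write $|\alpha\cap P|$ for the length of this subpath, or $0$. Since $G$ contains $18$-regular graphs of arbitrarily large girth isometrically, it fails property A \cite{Wil11}. So it is not exact.

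\begin{Lem}\label{Lem:ladder}
Let $U,V$ be disjoint, each a vertex, an edge or a block. Let $\alpha,\beta$ be geodesics from $U$ to $V$ which meet $U$ only in their first vertices and $V$ only in their last. Then there are decompositions $\alpha=\alpha_1\cdots\alpha_m$, $\beta=\beta_1\cdots\beta_m$ and paths $\sigma_0\subset U,\sigma_1,\dots,\sigma_m\subset V$ from $\alpha$ to $\beta$ such that for each $i$ one of the following holds.
\begin{enumerate}[\upshape(a)]
\item $\alpha_i=\beta_i$ is an edge, and $\sigma_{i-1},\sigma_i$ are its endpoints.
\item $\alpha_i\sigma_i\beta_i^{-1}\sigma_{i-1}^{-1}$ is a simple cycle in a block $P_i$, with $|\sigma_{i-1}|,|\sigma_i|\le\ell_{P_i}$ and $|\alpha_i|,|\beta_i|\ge\gamma_{P_i}/2-2\ell_{P_i}$.
\end{enumerate}
Moreover $|\sigma_0|\le\ell_U$ if $U$ is a block, and $|\sigma_m|\le\ell_V$ if $V$ is a block.
\end{Lem}
\begin{proof}
Call a van Kampen diagram reduced if each face bounds a simple cycle in a block, and faces sharing an edge lie in different blocks. Every closed path bounds a reduced diagram (\cite{GS}, Lemma 2.4). Consider the reduced diagrams with boundary $\alpha\tau\beta^{-1}\sigma^{-1}$, where $\sigma\subset U$ and $\tau\subset V$ are paths, required to have length at most $1$ when $U$, respectively $V$, is not a block. Take one with the fewest edges.

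The path $\sigma$ is simple in the diagram, since a closed subpath would bound a subdiagram that we could remove. If $U$ is a block, no face sharing an edge with $\sigma$ lies in $U$, since we could remove that face and that edge. No edge of $\sigma$ occurs twice on the boundary, so each lies on a face. The same holds for $\tau$.

If $\sigma$ is nontrivial, attach a new face, a \emph{cap}, bounded by $\sigma$ and two new edges. Add one new edge to $\alpha$ and the other to $\beta$. Do the same for $\tau$. The new diagram is bounded by two simple paths with common endpoints. It is therefore a chain of discs and of edges common to both paths.

Consider a face other than a cap, lying in a block $P$. Its interior arcs have length at most $\ell_P$ by (B1). An exterior arc contained in one side is geodesic, so it covers at most half of the boundary of the face. Hence an interior face has at least $7$ arcs, and a face whose only exterior arc lies in one side has at least $4$ interior arcs. The exterior arc of a cap lies in neither side. These are the hypotheses of Strebel's bigon theorem (\cite{GS}, Theorem 2.12). It states that each disc is a single face or a row of faces, in which consecutive faces share one arc joining the two sides and the two end faces contain the corners. In particular a cap is an end face, and it meets its neighbour in the single arc $\sigma$ or $\tau$.

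Removing the caps gives the decomposition, and (B1) gives the bounds on $\sigma_0$ and $\sigma_m$. In case (b) we have $|\alpha_i|+|\beta_i|\ge\gamma_{P_i}-2\ell_{P_i}$ and $\big||\alpha_i|-|\beta_i|\big|\le2\ell_{P_i}$, which yields the lower bound.
\end{proof}

Put $T=G\sqcup\cP$. For $v\in G$ and $t\in T$, let $[v,t]$ be the shortest path from $v$ to $t$ with the lexicographically first label. This choice is $G$-equivariant. Put
\[r_P(v,t)=|[v,t]\cap P|.\]

\begin{Lem}\label{Lem:run}
Let $P$ be a block.
\begin{enumerate}[\upshape(1)]
\item If $v,v'$ are adjacent, then $|r_P(v,t)-r_P(v',t)|\le5\ell_P$ for all $t\in T$.
\item Let $\beta$ be a geodesic from $v$ to a block $t$ which meets $t$ only in its last vertex. Then $|\beta|\le d(v,t)+\ell_t$ and $\big|r_P(v,t)-|\beta\cap P|\big|\le4\ell_P$.
\item For $v,v'\in P$, the last vertices of $[v,e]$ and $[v',e]$ in $P$ are at distance at most $\ell_P$.
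\end{enumerate}
\end{Lem}
\begin{proof}
We claim that $|\beta\cap P|\ge|\alpha\cap P|-4\ell_P$ in Lemma \ref{Lem:ladder}. Assume $|\alpha\cap P|>4\ell_P$. By (B1), a piece $\alpha_i$ of type (b) with $P_i\ne P$ is not contained in $P$, and meets $P$ in length less than $\ell_P$. So after removing less than $\ell_P$ from each end of $\alpha\cap P$, we are left with a path $\alpha_i\cdots\alpha_j$ whose pieces are of type (a) or have block $P$. Then $\beta_i\cdots\beta_j\subset P$ and $|\sigma_{i-1}|,|\sigma_j|\le\ell_P$. As $\alpha$ is geodesic, $|\beta_i\cdots\beta_j|\ge|\alpha_i\cdots\alpha_j|-2\ell_P$. This proves the claim.

For (1), take $V=t$ and let $U$ be the edge $vv'$. If one of the two paths starts with this edge, delete that first edge and let $U$ be the common starting vertex instead. For (2), take $U=\{v\}$ and $V=t$. For (3), take $U=P$ and $V=\{e\}$. All three statements are trivial when $U$ meets $V$.
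\end{proof}

For the rest of this section we choose the covers inductively. Suppose that $\Lambda_1,\dots,\Lambda_k$ are chosen. Let $d_k\ge1$ bound their diameters, and let $G_k$ be the group defined by these graphs alone ($G_0=F$). It is hyperbolic (\cite{Gru}, Theorem 2.16). Hence it acts amenably on its Gromov compactification, and right translations extend trivially to the boundary (\cite{BO}, Section 5.3). So there are an integer $N_k\ge2^k$ and a map $m_k\colon G_k\to\Prob(G_k)$, with all values supported in one finite set, such that
\begin{equation}\label{eq:m}
\begin{aligned}
\|m_k(sw)-s\,m_k(w)\|_1&\le2^{-k}&&(w\in G_k,\ s\in S^\pm),\\
\|m_k(wg)-m_k(w)\|_1&\le2^{-k}&&(|w|\ge N_k,\ |g|\le10d_k).
\end{aligned}
\end{equation}
For $n=k+1$ put
\[R_n=\max(2^n,N_0,\dots,N_{n-1}),\qquad\rho_n=2^{n+3}(\ell_n+R_n+d_{n-1}).\]
By Lemma \ref{Lem:cover}, choose an $n$-fine cover $\Lambda_n$ of such large girth that
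\begin{equation}\label{eq:big}
\gamma_n/2-2\ell_n\ge n\rho_n,\qquad|Q_n|\ge n\,|\{w\in F:|w|\le n\rho_n\}|.
\end{equation}

Call a map $a$ from $G$ to a set \emph{$c$-tame} if there is a map $\check a$ on $\cP$ with the following property. For every $R$, and for all blocks $P$ of sufficiently large index (depending on $R$),
\[a(v)=\check a(v^{-1}P)\quad\text{whenever } d(v,P)\le R\text{ and } r_P(v,e)\ge c\rho_P.\]
Call $a$ \emph{tame} if it is $c$-tame for some $c$. Any function of finitely many tame maps is tame. By Lemma \ref{Lem:run} (1) and $\ell_n/\rho_n\to0$, right translates of tame maps are tame.

The next proposition is the main step in the proof of Theorem \ref{Thm:B}. Parts (1) and (2) are a relative form of property A, in the spirit of \cite{Oza}. Part (3) says that, near a large block and far from the place where geodesics to $e$ leave it, the map forgets the position of $e$.

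\begin{Prop}\label{Prop:nu}
For every integer $c\ge2$ and every $\ve>0$, there are $R$ and a map $\nu\colon G\to\Prob(T)$ such that:
\begin{enumerate}[\upshape(1)]
\item $\|\nu_v-\nu_{v'}\|_1\le\ve$ for adjacent $v,v'$;
\item every $t$ in the support of $\nu_v$ satisfies $d(v,t)\le R$, and also $r_t(v,e)\ge(c-1)\rho_t$ if $t$ is a block;
\item the map $v\mapsto v^{-1}\nu_v$ is tame.
\end{enumerate}
\end{Prop}
\begin{proof}
Fix $k\ge c$ with $12\cdot2^{-k}\le\ve$, and put $N=N_k$. Let $\chi(x)=\min(1,\max(0,x))$. For a block $P$ of index $n$ put
\[\theta_P(v,t)=\chi\big(r_P(v,t)/\rho_n-c\big)\,\chi\big(2-d(v,P)/R_n\big).\]
If $\theta_P(v,t)>0$, then by Lemma \ref{Lem:run} (2) the path $[v,t]$ stays in $P$ from time $2R_n+\ell_n$ to time $\rho_n$. By (B1), this happens for at most one $P$ of index $n$. So we can define Markov operators on $\ell^1(T)$ by
\[K_{n,v}\delta_t=\Big(1-\sum_P\theta_P(v,t)\Big)\delta_t+\sum_P\theta_P(v,t)\delta_P,\]
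where $P$ runs over the blocks of index $n$. Put
\[\mu_v=K_{k+1,v}K_{k+2,v}\cdots\delta_e.\]
The product is finite, because $K_{n,v}\delta_e=\delta_e$ when $\rho_n>|v|$.

When $d(v,t)>N$, let $w(v,t)\in G_k$ be given by the first $N$ letters of $[v,t]$. Define
\[L_v\delta_t=\chi\big(2-d(v,t)/N\big)\,\delta_t+\Big(1-\chi\big(2-d(v,t)/N\big)\Big)\,v\,m_k(w(v,t)).\]
Here $m_k(w(v,t))$ is pushed forward to $G$, and the second term vanishes when $d(v,t)\le N$. Finally put $\nu_v=L_v\mu_v$.

\emph{Proof of }(2). The bound on distances is clear. We show by downward induction on the index that every block $t$ which receives mass in the formation of $\mu_v$ satisfies
\begin{equation}\label{eq:deep}
r_t(v,e)\ge(c-1)\rho_t.
\end{equation}
The mass comes from some $t'$ with $r_t(v,t')>c\rho_t$. Either $t'=e$, and we are done, or $t'$ is a block of larger index, which meets $[v,e]$ by induction. In the second case, apply Lemma \ref{Lem:run} (2) to the part of $[v,e]$ ending at its first vertex in $t'$. This gives $r_t(v,e)\ge c\rho_t-4\ell_t$, and \eqref{eq:deep} follows.

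\emph{Proof of }(3). Let $P$ have index $n>k$, and suppose $d(v,P)\le R_n$ and $r_P(v,e)\ge(c+2)\rho_n$. Let $t$ be in the support of $K_{n+1,v}K_{n+2,v}\cdots\delta_e$. We claim that $\theta_P(v,t)=1$. This is clear if $t=e$. Otherwise $t$ is a block of index greater than $n$, and $r_t(v,e)>R_n+d_n$ by \eqref{eq:deep}. All of $P$ lies within $R_n+d_n$ of $v$, so $[v,e]$ leaves $t$ later than it leaves $P$. By (B1), it enters $t$ no earlier than $\ell_n$ steps before it leaves $P$. Lemma \ref{Lem:run} (2) now gives $r_P(v,t)\ge(c+2)\rho_n-5\ell_n\ge(c+1)\rho_n$, which proves the claim.

Consequently $\nu_v=L_vK_{k+1,v}\cdots K_{n-1,v}\delta_P$. These operators depend equivariantly on $v$, so
\[v^{-1}\nu_v=L_eK_{k+1,e}\cdots K_{n-1,e}\,\delta_{v^{-1}P}.\]
Since $R_n\to\infty$, this proves (3).

\emph{Proof of }(1). Let $v'=vs$ with $s\in S^\pm$. By Lemma \ref{Lem:run} (1), we have $|\theta_P(v,t)-\theta_P(v',t)|\le2\cdot2^{-n}$ for $P$ of index $n$. For each $t$, at most two such blocks contribute. Hence $\|K_{n,v}-K_{n,v'}\|\le8\cdot2^{-n}$, and $\|\mu_v-\mu_{v'}\|_1\le8\cdot2^{-k}$. It remains to show that
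\begin{equation}\label{eq:L}
\|L_v\delta_t-L_{v'}\delta_t\|_1\le4\cdot2^{-k}\quad\text{for $t$ in the support of }\mu_v.
\end{equation}
If $d(v,t)\le N$ or $d(v',t)\le N$, the left side is at most $2/N$. Otherwise apply Lemma \ref{Lem:ladder} to $[v,t]$ and $[v',t]$, as in the proof of Lemma \ref{Lem:run} (1). Let $i$ be minimal with $|\alpha_1\cdots\alpha_i|\ge N$.

We claim that every block $P_j$ with $j\le i$ has index at most $k$. Suppose that $P_j$ has index $n>k$. Then $d(v,P_j)\le N\le R_n$, and $r_{P_j}(v,t)\ge n\rho_n$ by \eqref{eq:big}. So $\theta_{P_j}(v,t)=1$. If $t$ is a block of index at most $n$, then $d(v,t)<2R_t<\rho_n$, which is absurd. In all other cases $K_{n,v}$ removes all mass from $t$, and the operators applied after it give none back. This contradicts the choice of $t$ and proves the claim.

Thus the relations given by the first $i$ pieces hold in $G_k$. Let $a$ and $b$ be the labels of the parts of $[v,t]$ and $[v',t]$ ending with $\alpha_i$ and $\beta_i$. Then $a\sigma_i=sb$ in $G_k$. We also have $|\sigma_i|\le d_k$, $N\le|a|\le N+d_k+1$ and $\big||a|-|b|\big|\le d_k+1$. Hence $s\,w(v',t)=w(v,t)g$ with $|g|\le4d_k+3\le10d_k$. The element $w(v,t)$ has length $N$ in $G_k$, because its image in $G$ does. By \eqref{eq:m},
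\[\|m_k(w(v,t))-s\,m_k(w(v',t))\|_1\le2\cdot2^{-k}.\]
The change in the coefficients of $L_v$ contributes at most $2/N$. This gives \eqref{eq:L}.
\end{proof}

\section{Proofs of the main results}
\begin{proof}[Proof of Theorem \ref{Thm:A}]
We construct a separable nuclear $G$-\Cs-algebra $D$ with the WCP such that $D\rtimes G$ is not nuclear. Then $A=\cT(D)$ and the algebra $B$ of Proposition \ref{Prop:pair} are as required, because $A\rtimes G$ has a conditional expectation onto $D\rtimes G$. Amenable actions on nuclear algebras have nuclear crossed products (\cite{BEW2}, Section 7.1), so the action on $A$ is not amenable.

\emph{Construction.} Take $Z$ and $\Theta_n$ from Lemma \ref{Lem:girth}. The degrees are bounded, so a proper edge colouring makes the $\Theta_n$ labelled graphs over one finite set $S$. Choose $n$-fine covers $\Lambda_n$. Attach trees to $\Theta_n$ and $\Lambda_n$ to complete them to Schreier graphs $W_n$ and $\widehat W_n$ of $F$. Then $\widehat W_n\to W_n$ is a finite cover. Let $W=\bigsqcup W_n$ and $Y=\bigsqcup\Theta_n$, and let $p$ be the characteristic function of $Y$. Let $\psi\colon W\to G$ send a point of $W_n$ to the nearest vertex of $\Theta_n\subset G$. Put
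\[\kappa(y,w)=\psi(y)^{-1}\psi(yw)\qquad(y\in W,\ w\in F).\]
For each $w$, the map $\kappa(\cdot,w)$ has relatively compact range.

By Lemma \ref{Lem:sep}, there is a separable unital $F$-\Cs-subalgebra $C_1\subset\ell^\infty(W)$ with $C_1\rtimes F\subset\ell^\infty(W)\rtimes F$, which contains $c_0(W)$, $p$, and all $f(\kappa(\cdot,w))$ for $f\in C_0(G)$ and $w\in F$. Let $C=C_0(\Omega)$ be the ideal of $C_1$ generated by the translates of $p$. Then $W$ is open and dense in $\Omega$, and $\kappa$ extends to a continuous cocycle on $\Omega\times F$. Put $I=c_0(W)\rtimes F$.

Let $\varpi$ be the natural representation of $C\rtimes F$ on $\bigoplus\ell^2(\widehat W_n)$, and let $J$ be its kernel. For a reduced word $w$ we have $pu_wp=v_w$. So Lemma \ref{Lem:corner} gives $\operatorname{dist}(b,I)\le\|\varpi(b)\|$ for all $b\in p(C\rtimes F)p$. As $p$ is full, it follows that $J\subset I$. The algebra $\varpi(I)$ consists of compact operators and acts non-degenerately. Hence $I/J$ is a nuclear essential ideal of $(C\rtimes F)/J$.

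Let $F$ act on $\Omega\times G$ by $(y,g)w=(yw,g\kappa(y,w))$. This commutes with left translation by $G$, so $D'=C_0(\Omega\times G)\rtimes F$ is a $G$-\Cs-algebra. The homeomorphism $(y,g)\mapsto(y,g\psi(y)^{-1})$ of $W\times G$ identifies the ideal $C_0(W\times G)\rtimes F$ with $I\otimes C_0(G)$, where $G$ acts on the second factor. Define
\[D=D'/(J\otimes C_0(G)).\]

\emph{The WCP.} Put $\IK=\IK(L^2(G))$, and let $\varrho$ be the right regular representation. We have $D'\rtimes G=C_0(\Omega,\IK)\rtimes F$, where $w$ sends $f$ to the function $y\mapsto\Ad\varrho_{\kappa(y,w)}(f(yw))$. The unitaries $y\mapsto\varrho_{\kappa(y,w)}$ give an exterior equivalence with the action that is trivial on $\IK$. Hence
\[D'\rtimes G\cong(C\rtimes F)\otimes\IK.\]
On the ideal $(I\otimes C_0(G))\rtimes G$, this isomorphism differs from the usual identification with $I\otimes\IK$ by conjugation with the unitary multiplier $y\mapsto\varrho_{\psi(y)}$. So it carries $(J\otimes C_0(G))\rtimes G$ onto $J\otimes\IK$. Therefore
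\[D\rtimes G\cong\big((C\rtimes F)/J\big)\otimes\IK,\]
and $((I/J)\otimes C_0(G))\rtimes G$ is an essential ideal of $D\rtimes G$. By (W3), the map $D\rtimes G\to D\rc G$ is injective on this ideal. Hence it is injective.

\emph{Nuclearity of $D$.} Put $\Omega_\infty=\Omega\setminus W$ and $Y_\infty=\overline Y\setminus W$. The algebra $D$ is an extension of $D_\infty=C_0(\Omega_\infty\times G)\rtimes F$ by the nuclear algebra $(I/J)\otimes C_0(G)$. Let $U\subset G$ be open and relatively compact, and put $O=Y_\infty\times U$.

Suppose that $(y,g)\in O$ and that distinct $w_1,\dots,w_m\in F$ move $(y,g)$ into $O$. Approximate $y$ by a point $y'\in\Theta_n$ with $n$ large. Then the points $y'w_i$ lie in $\Theta_n$, they are distinct since the girth is large, and $\psi(y'w_i)\in\psi(y')U^{-1}U$. So $m\le M:=\sup_{h\in G}|Z\cap hU^{-1}U|<\infty$.

The regular representations therefore embed a dense $*$-subalgebra of the hereditary subalgebra generated by $C_0(O)$ into a product of matrix algebras of size at most $M$. This $*$-algebra satisfies the Amitsur--Levitzki identity of degree $2M$, and so does its closure. The closure is thus subhomogeneous, and the ideal it generates is nuclear. As $U$ increases to $G$, these ideals exhaust $D_\infty$. So $D_\infty$ and $D$ are nuclear.

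\emph{Non-nuclearity of $D\rtimes G$.} This algebra has $(C_0(\Omega_\infty)\rtimes F)\otimes\IK$ as a quotient. A commutative algebra with nuclear crossed product by a discrete group has the WCP (\cite{Ana87}, Th\'eor\`eme 4.5 and Proposition 4.8). So it suffices to show that $C_0(\Omega_\infty)$ fails the WCP. Let $d$ be the degree function of $Y$, and put
\[b=d^{-1/2}\Big(\sum\nolimits_{s\in S^\pm}v_s\Big)d^{-1/2}.\]
The vector $d^{1/2}1_{\Theta_n}\in\ell^2(W_n)$ is fixed by $b$. Any cluster point of the corresponding vector states vanishes on $I$. So $b$ has norm at least $1$ in $C_0(\Omega_\infty)\rtimes F$.

In a regular representation at a point of $\Omega_\infty$, the element $b$ is the normalized adjacency operator of a forest with all degrees at least $3$. Root each tree, and use $2|xx'|\le\sqrt2|x|^2+|x'|^2/\sqrt2$ on each edge from a child to its parent. This bounds the norm by $\max_{j\ge3}(j+1)/(\sqrt2j)<1$.
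\end{proof}

\begin{Rem}
The same exterior equivalence identifies $D_\infty\rc G$ with $(C_0(\Omega_\infty)\rc F)\otimes\IK$. So the quotient $D_\infty$ of $D$ fails the WCP. For exact groups the WCP passes to quotients, since both crossed products are exact functors. Thus, for second countable $G$, the functoriality asked for in question (c) of \cite{Ana}, Section 9.2, holds for all surjections if and only if $G$ is exact.
\end{Rem}

\begin{proof}[Proof of Theorem \ref{Thm:B}]
Let $G$ be the group of Section \ref{Sec:sc}, with the inductively chosen covers. The bounded tame functions $G\to\mathbb C$ form a unital $*$-subalgebra $\mathcal A\subset\ell^\infty(G)$, invariant under right translations. Write its closure as $C(X_1)$, and choose a minimal closed invariant subset $X_2\subset X_1$. We show that $C(X_2)$ has the WCP.

Fix a finite sum $f=\sum a_gu_g$ with $a_g\in\mathcal A$. Let $\|f\|_{\rm r}$ be its norm in $C(X_2)\rc G$. Choose an integer $c\ge2$ such that all $a_g$ are $(c-1)$-tame. We may take the functions $\check a_g$ bounded. Put $\check f=\sum\check a_gu_g\in\ell^\infty(\cP)\rtimes G$. Let $q_R$ be the characteristic function of the blocks within distance $R$ of $e$, and $z_m$ that of the blocks of index at least $m$. For $b=\sum b_gu_g$, write $b^y$ for its image in the regular representation at a point $y$:
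\[(b^y\xi)(v)=\sum\nolimits_g(v\cdot b_g)(y)\,\xi(vg)\qquad(\xi\in\ell^2(G)).\]
Let $P_n$ be a block of index $n$.

\emph{Step 1: $\limsup_n\|(q_R\check fq_R)^{P_n}\|\le\|f\|_{\rm r}$ for every $R$.}
Let $P$ be any block of large index $n$, and let $P^+$ be its $R$-neighbourhood. By Lemma \ref{Lem:run} (1) and (3), the points $v\in P^+$ with $r_P(v,e)<c\rho_n$ lie in a ball of radius
\[c\rho_n+5R\ell_n+\ell_n+R\le n\rho_n.\]
By \eqref{eq:big}, there are at most $|Q_n|/n$ of them. Apply this to $P=hP_n$ for $h\in G$. We find that $a_g(hv)=\check a_g(v^{-1}P_n)$ for all $g$ and all but at most $|Q_n|/n$ points $v\in P_n^+$. Fix $x\in X_2$. It is a limit of evaluations at points $h\in G$, and $P_n^+$ is finite. So
\[(v\cdot a_g)(x)=\check a_g(v^{-1}P_n)\]
for all $g$ and all $v\in P_n^+$ outside a set $E$ with $|E|\le|Q_n|/n$.

The operator $M=(q_R\check fq_R)^{P_n}$ is the compression of $\check f^{P_n}$ to $\ell^2(P_n^+)$. It commutes with left translation by the stabilizer of $P_n$, which has order $|Q_n|$ and acts freely. Choose unit vectors $\xi,\eta\in\ell^2(P_n^+)$ with $\langle\eta,M\xi\rangle=\|M\|$. The average of $\|(h\eta)|_E\|^2$ over $h$ in the stabilizer is at most $|E|/|Q_n|$. After translating both vectors, we may assume $\|\eta|_E\|^2\le1/n$. Then
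\[\|M\|\le|\langle\eta,f^x\xi\rangle|+n^{-1/2}\sum\nolimits_g(\|a_g\|+\|\check a_g\|).\]
Since $\|f^x\|\le\|f\|_{\rm r}$, Step 1 follows.

\emph{Step 2: $\lim_m\|q_R\check fq_Rz_m\|\le\|f\|_{\rm r}$, the norm being that of $\ell^\infty(\cP)\rtimes G$.}
Let $\mathcal C\subset\ell^\infty(\cP)$ be the ideal generated by the translates of $q_0$. It contains $q_R$. On $\mathcal C\rtimes G$ consider the \Cs-seminorms
\[\|b\|'=\lim_m\|bz_m\|,\qquad\|b\|''=\limsup_n\|b^{P_n}\|.\]
A block containing $e$ and $g$ contains a geodesic between them. So every finitely supported $b\in q_0(\mathcal C\rtimes G)q_0$ is the image of an element $\sum a_wv_w\in\ell^\infty(\cP)\rtimes F$ as in Lemma \ref{Lem:corner}, with $W=\cP$ and $p=q_0$; see (B2). Moreover $b^{P_n}$ is the action of this sum on $\ell^2(P_n)=\ell^2(\Lambda_n)$. That lemma gives $\|b\|'\le\|b\|''$ on the corner. As $q_0$ is full, the kernel of $\|\cdot\|''$ lies in that of $\|\cdot\|'$, so the inequality holds on all of $\mathcal C\rtimes G$. Now apply Step 1.

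\emph{Step 3: the WCP.}
Let $(\pi,u)$ be a unital covariant representation of $C(X_2)$ on $\fH$, regarded as one of $C(X_1)$. Given $\ve>0$, take $\nu$ and $R$ from Proposition \ref{Prop:nu}. Consider the bounded tame maps $\eta\colon G\to\ell^2(T)$ whose values are supported within a bounded distance of $e$, the bound depending only on $\eta$. The pointwise inner product takes values in $\mathcal A$, so these maps complete to a Hilbert $C(X_1)$-module $\mathcal E$. The algebra $\ell^\infty(T)$ acts on $\mathcal E$ by multiplying the values, and $G$ acts compatibly by $(g\eta)(v)=g(\eta(vg))$.

The map $\xi(v)=(v^{-1}\nu_v)^{1/2}$ belongs to $\mathcal E$, and $\langle\xi,\xi\rangle=1$. Since $(g\xi)(v)=(v^{-1}\nu_{vg})^{1/2}$, we have $\|g\xi-\xi\|\le|g|\sqrt\ve$.

On $\mathcal E\otimes_\pi\fH$ define
\[\pi_1(a)=1\otimes\pi(a),\qquad\pi_2(\phi)=\phi\otimes1,\qquad u'_g(\eta\otimes h)=g\eta\otimes u_gh,\]
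for $a\in C(X_2)$ and $\phi\in\ell^\infty(T)$. The first formula makes sense because $C(X_2)$ is commutative. The representations $\pi_1,\pi_2$ commute and are covariant for $u'$. Put $f'=(\pi_1\rtimes u')(f)$. The isometry $Vh=\xi\otimes h$ satisfies $V^*\pi_1(a)u'_gV=\pi(a\langle\xi,g\xi\rangle)u_g$. Hence
\begin{equation}\label{eq:V}
\|(\pi\rtimes u)(f)-V^*f'V\|\le\sqrt\ve\sum\nolimits_g|g|\,\|a_g\|.
\end{equation}

The projection $e_m=\pi_2(z_m)$ commutes with $f'$. Let $T_m$ consist of $G$ and the blocks of index less than $m$. This is a proper $G$-set, and only finitely many of its elements lie within a given distance of $e$. So $c_0(T_m)$ acts non-degenerately on the range of $1-e_m$. By (W3), $\|f'(1-e_m)\|\le\|f\|_{\rm r}$.

For large $m$, Proposition \ref{Prop:nu} (2) and the tameness of $a_g$ give
\[V^*e_m\pi_1(a_g)=V^*e_m\pi_2(\check a_g),\qquad e_mV=\pi_2(q_R)e_mV.\]
Therefore $V^*e_mf'e_mV=V^*e_m(\pi_2\rtimes u')(q_R\check fq_Rz_m)e_mV$. It follows that
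\[\|V^*f'V\|\le\max\big(\|f\|_{\rm r},\ \|q_R\check fq_Rz_m\|\big).\]
Letting $m\to\infty$, Step 2 gives $\|V^*f'V\|\le\|f\|_{\rm r}$. Letting $\ve\to0$ in \eqref{eq:V}, we obtain $\|(\pi\rtimes u)(f)\|\le\|f\|_{\rm r}$. So $C(X_2)$ has the WCP.

\emph{Step 4: conclusion.}
Tame functions with finitely many values are dense in $\mathcal A$, so $C(X_2)$ is generated by projections. Lemma \ref{Lem:sep} gives a metrizable totally disconnected factor $X$ of $X_2$ such that $C(X)$ has the WCP. It is minimal. It is infinite, since otherwise the WCP would make a finite index subgroup of $G$ amenable. So $X$ is the Cantor set. A non-exact group has no amenable action on a compact space. Finally, Lemma \ref{Lem:simple} and Proposition \ref{Prop:pair}, applied to $D=C(X)$, give $A\subset B$.
\end{proof}

\begin{Rem}\label{Rem:exact}
A second countable locally compact exact group acts amenably on a compact metrizable space $X$ \cite{BCL}. If the group is not amenable, Proposition \ref{Prop:pair} with $D=C(X)$ gives unital Kirchberg algebras $A\subset B$ as in Theorem \ref{Thm:B}. This extends the unital result of \cite{Suz} to non-discrete groups. The existence of $A$ in this case is already known \cite{OS}.
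\end{Rem}

\begin{proof}[Proof of Theorem \ref{Thm:C}]
Let $H$ be the group of Section \ref{Sec:sc} for the trivial covers $\Lambda_n=\Theta_n$. Put $L=\bigoplus_H\mathbb Z/2$ and $G=L\rtimes H$. Identify $\mathrm C^*(L)$ with $C(2^H)$, where $2^H$ is the space of subsets of $H$. Define a projection $b\in\mathbb C[L]$ as follows: $b(\Sigma)=1$ if and only if $\Sigma$ contains $e$ and at most $18$ of its neighbours. Put
\[f=b\Big(\sum\nolimits_{s\in S^\pm}u_s\Big)b\in\mathbb C[G].\]
We show that $f\ge-17$ in $\mathrm C^*_{\rm r}(G)$, whereas for every nonzero unital $G$-\Cs-algebra $A$ some state on $A\rtimes G$ takes the value $-18$ at $f$. Since $\mathrm C^*_{\rm r}(G)\subset A\rc G$, this proves the theorem.

\emph{The reduced bound.} We have $\mathrm C^*_{\rm r}(G)=C(2^H)\rc H$. In each regular representation, $f$ is the adjacency operator of an induced subgraph $\Gamma$ of the Cayley graph of $H$ with degrees at most $18$.

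For $v\ne e$, call the first edge of $[v,e]$ the \emph{parent edge} of $v$. If $[v,e]$ begins with a path of length at least $8\ell_P$ in a block $P$, put $P(v)=P$. By (B1) there is at most one such block. Let $vv'$ be an edge which is the parent edge of neither endpoint. Apply Lemma \ref{Lem:ladder} to $[v,e]$ and $[v',e]$, with $U$ this edge. Since $\sigma_0$ is nontrivial, the first piece is of type (b). Hence $P(v)$ and $P(v')$ are defined and equal.

The edges $vv'$ of $\Gamma$ with $P(v)=P(v')$ form a disjoint union of induced subgraphs of blocks. Their adjacency operator is therefore at least $-2\sqrt{17}$. All other edges of $\Gamma$ are parent edges. Their adjacency operator is $M+M^*$, where the $0$--$1$ matrix $M$ has at most one nonzero entry in each row and at most $18$ in each column. So $\|M\|\le\sqrt{18}$, and $f\ge-2\sqrt{17}-2\sqrt{18}>-17$.

\emph{The state.} Put $A_1=A\rtimes L$. Then $C(2^H)\subset A_1$ unitally, and $A\rtimes G=A_1\rtimes H$. Let $P_n$ be a block of index $n$, and let $\omega_n$ be a state on $A_1$ extending evaluation at $P_n\in2^H$. For a finite sum $x=\sum x_hu_h$ with $x_h\in A_1$, put $x(v,w)=v\cdot x_{v^{-1}w}$ and
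\[\varphi_n(x)=\frac1{|P_n|}\sum_{v,w\in P_n}(-1)^{d(v,w)}\,\omega_n(x(v,w)).\]
Then $\varphi_n(1)=1$, $\varphi_n(f)=-18$, and $|\varphi_n(x)|\le\sum\|x_h\|$. We have
\[(x^*x)(v,w)=\sum\nolimits_{z\in H}x(z,v)^*x(z,w).\]
Fix $x$ and let $n$ be large. For each $z$, the vertices $v\in P_n$ with $x(z,v)\ne0$ lie in a ball of $P_n$ whose radius is small compared with the girth. On such a ball, $(-1)^{d(v,w)}=\epsilon(v)\epsilon(w)$ for some signs $\epsilon(v)$. The contribution of $z$ to $|P_n|\varphi_n(x^*x)$ is therefore $\omega_n(y^*y)$, where $y=\sum_{v\in P_n}\epsilon(v)x(z,v)$. So $\varphi_n(x^*x)\ge0$ for large $n$. Any pointwise cluster point of $(\varphi_n)$ is thus a positive functional on the algebraic crossed product. It extends to the required state on $A_1\rtimes H$.
\end{proof}

\begin{Rem}
By \cite{BEW1}, $\mathrm C^*_{\rm inj}(G)$ is the closure of $\mathbb C[G]$ in $\ell^\infty(G)\rtimes G$. Taking $A=\ell^\infty(G)$ above shows that the canonical map $\mathrm C^*_{\rm inj}(G)\to \mathrm C^*_{\rm r}(G)$ is not injective.
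\end{Rem}

\end{document}
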